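\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dimH}{\dim_{\mathcal H}}

\title{Partial regularity of the crack for cohesive free discontinuity problems with power-like surface density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove partial regularity of the jump set for minimizers of scalar cohesive fracture energies in every dimension. The surface density is a concave function of the opening that vanishes at zero like a power $t^\theta$, $0<\theta<1$, and the coefficients are H\"older continuous. Outside a set of dimension at most $n-2+\theta/(2-\theta)<n-1$, every jump point has a neighbourhood in which the closed crack is a $C^{1,\sigma}$-hypersurface.
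\end{abstract}

\section{Introduction and statements}

In the variational theory of fracture, a cracked body minimizes the sum of an elastic energy and a surface energy carried by the crack. The model functional in antiplane shear is
\begin{equation}\label{model}
\F_0(u;\Omega)=\int_\Omega|\nabla u|^2\,dx+\int_{J_u\cap\Omega}g([u])\,d\Hn ,
\end{equation}
where $u\in SBV(\Omega)$, $J_u$ is the jump set and $[u]=|u^+-u^-|$ is the opening. The choice $g\equiv1$ gives brittle fracture and the Mumford--Shah functional. In the cohesive models that go back to G.~I.~Barenblatt \cite{Bar}, $g$ is concave and tends to zero with the opening. When $g(t)/t\to\infty$ as $t\to0$, minimizers exist in $SBV$ by the theory of L.~Ambrosio \cite{Amb}. The basic examples are the power laws, which also arise as limits of phase-field models \cite{CFI}.

In the brittle case, E.~De Giorgi, M.~Carriero \& A.~Leaci \cite{DCL} proved that the jump set is essentially closed. G.~David \cite{Dav} in the plane, and L.~Ambrosio, N.~Fusco \& D.~Pallara \cite{AFP2} in every dimension, proved that it is a $C^{1,\sigma}$-hypersurface near $\Hn$-almost every point. The exceptional set has dimension less than $n-1$ \cite{Rig}, and a proof of the planar Mumford--Shah conjecture was recently given in \cite{Dea}. Densities that depend on the traces of $u$ were treated by D.~Bucur \& S.~Luckhaus \cite{BL}, by D.~Kriventsov \cite{Kri}, and by M.~Friedrich, C.~Labourie \& K.~Stinson \cite{FLS}. In these works the density is bounded away from zero along the crack.

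Much less is known when $g(0^+)=0$. For laws with finite slope at zero, G.~Dal Maso \& A.~Garroni \cite{DMG} bounded the gradient in regions where the minimizer is already known to be $C^1$. L.~Caffarelli, F.~Cagnetti \& A.~Figalli \cite{CCF} studied cracks confined to a given hyperplane. To our knowledge, whether a \emph{free} cohesive crack is smooth almost everywhere has remained open, even for $g(t)=\sqrt t$ in the plane. The brittle theory starts from density estimates for $\Hn$ on the crack, and these are not available here. The energy does not bound $\Hn(J_u)$, and cracks of tiny opening could accumulate everywhere along a larger one.

In this paper we answer the question for concave laws that are power-like at zero. Let $g\colon[0,\infty)\to[0,\infty)$ be concave, with $g(0)=0$ and $g>0$ elsewhere, and let $g'$ be its right derivative. We assume that
\begin{equation}\label{hg}
0<\liminf_{t\to0^+}\frac{tg'(t)}{g(t)}\le\theta:=\limsup_{t\to0^+}\frac{tg'(t)}{g(t)}<1 .
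\end{equation}
This covers $t^\theta$, $1-e^{-t^\theta}$ and $\min\{t^\theta,1\}$. Let $\Omega\subset\R^n$ be bounded and open, $n\ge2$. Let $A$ be a symmetric, uniformly elliptic matrix field of class $C^{0,\mu}$, with $0<\mu<1$. For Borel sets $U\subset\Omega$ we define
\begin{equation}\label{defF}
\F(u;U)=\int_U\langle A\nabla u,\nabla u\rangle\,dx+\int_{J_u\cap U}g([u])\,\langle A\nu_u,\nu_u\rangle^{1/2}\,d\Hn .
\end{equation}

\begin{Def}[$\kappa$-minimizers]
Let $\kappa\ge0$. A function $u\in SBV(\Omega)\cap L^\infty(\Omega)$ with finite energy is a $\kappa$-minimizer of $\F$ if
\[
\F(u;\Omega)\le\F(v;\Omega)+\kappa\int_\Omega|u-v|\,dx
\]
for every $v\in SBV(\Omega)\cap L^\infty(\Omega)$ with $\{u\ne v\}\Subset\Omega$.
\end{Def}

Bounded local minimizers correspond to $\kappa=0$. Our main result is the following.

\begin{Thm}\label{main}
Let $u$ be a $\kappa$-minimizer of $\F$ and let $K=\overline{J_u}\cap\Omega$. Then
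\begin{itemize}
\item[a)] there is a set $\Gamma\subset J_u$, relatively open and dense in $K$, which is a $C^{1,\mu/4}$-hypersurface and to which $u$ extends continuously from each side;
\item[b)] $\displaystyle\dimH(J_u\setminus\Gamma)\le n-2+\frac{\theta}{2-\theta}<n-1$;
\item[c)] $\displaystyle\dimH K\le n-1+\frac{\theta}{2-\theta}<n$, and $u\in C^{1,\mu}_{\rm loc}(\Omega\setminus K)$.
\end{itemize}
\end{Thm}

Thus all the surface energy is carried by a $C^{1,\mu/4}$-hypersurface, and no other crack comes near any of its points. We do not prove that $\Hn(K\setminus J_u)=0$, and we do not know whether this holds. Laws with finite slope at zero and vector-valued displacements are not covered.

We follow the scheme of L.~Esposito, L.~Lamberti \& G.~Pisante \cite{ELP} for free interfaces with an ellipsoidal surface density that is H\"older continuous in the position; their work builds on \cite{FJ,Simm}. One freezes the density at a point by an affine map, and proves a decay estimate for the bulk part wherever the interface is close to a hyperplane. A cohesive crack fits this scheme once the two traces of $u$ are H\"older continuous, because $g([u])\langle A\nu,\nu\rangle^{1/2}$ is then a density of exactly that kind. To reach this situation we take three steps.
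\begin{enumerate}
\item Near \emph{every} jump point, $u$ is uniformly close to two values. We round the intermediate values at a random threshold and use the concavity of $g$. This is an elimination property in the spirit of G.~P.~Leonardi \cite{Leo}, for a continuum of phases. It produces a flat interface $\partial E$, on either side of which $u$ may still have small cracks.
\item If the oscillation of $u$ on one side falls below the critical amplitude, which is $r^{1/(2-\theta)}$ for a power law, then it decays at smaller scales and that side has no cracks near the centre. The compactness argument is modelled on \cite{DCL,FJ,ELP}.
\item The oscillation is subcritical at most points of $\partial E$. Finiteness of the energy is not enough for this. We compare $u$ with the constant extension of a slice parallel to the interface, and find that a layer of thickness $t$ carries energy almost of order $t$. This gains one dimension. The comparison is a flat version of the cone comparison behind monotonicity formulas; related local bounds for microstructures appear in \cite{Con}.
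\end{enumerate}

Section \ref{s2} contains the preliminaries. Sections \ref{s3} and \ref{s4} carry out the first step, Section \ref{s5} the second and Section \ref{s6} the third. Theorem \ref{main} is proved in Section \ref{s7} and applied to a minimum problem in Section \ref{s8}.

\section{Notation and preliminaries}\label{s2}

We refer to \cite{AFP} for $BV$ functions and to \cite{Ma} for sets of finite perimeter. The set $S_u$ of approximate discontinuity points is $\sigma$-finite for $\Hn$, and $\Hn(S_u\setminus J_u)=0$. On $J_u$ we order the traces so that $u^-<u^+$. We write $y=(y',y_n)$, and $\mathbf D_r$ is the ball of radius $r$ in $\R^{n-1}$. Suprema and oscillations are essential ones. Constants $c,C>0$ may depend on the data, on $u$, on the base point $x_0$ and on the exponents fixed below, but never on the balls under consideration.

We fix $\vartheta\in(\theta,1)$ and $\gamma\in(0,1)$ with
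\begin{equation}\label{gamma}
\gamma(2-\vartheta)>1,\qquad 2\gamma-1\ge\mu,
\end{equation}
and set $d=\vartheta/(2-\vartheta)<1$. The function $g$ is nondecreasing. By \eqref{hg} there are $t_0,\theta_0>0$ such that $\theta_0g(t)\le tg'(t)\le\vartheta g(t)$ on $(0,t_0]$. Hence
\begin{align}
&\sigma^{\vartheta}g(t)\le g(\sigma t)\le\sigma^{\theta_0}g(t)&&\text{for }0<\sigma\le1,\ t\le t_0,\label{g1}\\
&g(t)-g(t')\ge\theta_0\frac{g(M)}M(t-t')&&\text{for }0\le t'\le t\le M\le t_0.\label{g2}
\end{align}
In particular $g(0^+)=0$ and $g(t)/t\to\infty$ as $t\to0$.

We shall slice by hyperplanes. Let $u\in SBV(\mathbf D_r\times I)$ be bounded. For a.e.\ $t\in I$ the function $u(\cdot,t)$ belongs to $SBV(\mathbf D_r)$ and is the trace of $u$ from both sides of $\{y_n=t\}$. If $e(t)$ is its $(n-1)$-dimensional energy \eqref{model}, then
\begin{equation}\label{slice}
\int_{I'}e(t)\,dt\le\F_0(u;\mathbf D_r\times I')\qquad\text{for every interval }I'\subset I.
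\end{equation}
This follows from the theorems on one-dimensional restrictions \cite[Section 3.11]{AFP}, applied to $u$ and to $u(\cdot,t)$ along horizontal lines, and from the coarea formula on the rectifiable set $J_u$.

The next lemma is a form of De Giorgi's iteration.

\begin{Lem}\label{DG}
Let $z\in BV(B_r)$ and $M,\sigma>0$. Suppose that
\[
|D(z-k)_+|(B_\rho)\le C_0\frac{Mr}{(R-\rho)^2}\,|\{z>k\}\cap B_R|
\]
for $\sigma M\le k\le2\sigma M$ and $r/2\le\rho<R\le r$. There is $\delta=\delta(n,C_0,\sigma)>0$ such that $|\{z>\sigma M\}\cap B_r|\le\delta r^n$ implies $z\le2\sigma M$ in $B_{r/2}$.
\end{Lem}
\begin{proof}
Let $k_j=\sigma M(2-2^{-j})$, $\rho_j=\frac r2(1+2^{-j})$ and $V_j=r^{-n}|\{z>k_j\}\cap B_{\rho_j}|$. For small $\delta$, the function $(z-k_j)_+$ vanishes on half of $B_{\rho_{j+1}}$. The Sobolev--Poincar\'e inequality gives $V_{j+1}\le(C(n)C_0\sigma^{-1}8^jV_j)^{n/(n-1)}$. Thus $V_j\to0$ if $V_0$ is small.
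\end{proof}

Let $0\le\omega\le1$. A set $E$ is an \emph{$\omega$-quasi-minimizer} in an open set $U$ if $P(E;B)\le(1+\omega)P(F;B)$ whenever $B\subset U$ is a ball and $E\triangle F\Subset B$. The usual volume and perimeter density estimates then hold with dimensional constants. Therefore $E$ and its complement have open representatives $E^+$ and $E^-$ with common boundary $\partial E$, and $\Hn(U\cap\partial E\setminus\partial^*E)=0$. We call $B_r(x)$ \emph{$\eta$-flat} if, for some unit vector $\nu$,
\[
\{y\in B_r(x):\pm\langle y-x,\nu\rangle>\eta r\}\subset E^\pm .
\]
The following fact is well known; compare \cite{AP,GNR}.

\begin{Lem}\label{flat}
For every $\eta>0$ there is $\eta'>0$ with the following property. If $E$ is an $\eta'$-quasi-minimizer in $B_r(x)$, $x\in\partial E$ and $B_r(x)$ is $\eta'$-flat, then $B_\rho(x)$ is $\eta$-flat for all $\rho\le r$.
\end{Lem}
\begin{proof}
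By De Giorgi's theorem, if $0\in\partial E$, $E$ minimizes the perimeter in $B_1$ and $B_1$ is $\bar\eta$-flat with $\bar\eta\le\eta_0(n)$, then $\partial E\cap B_{1/2}$ is a graph with $C^2$ norm at most $C(n)\bar\eta$. As $\omega\to0$, $\omega$-quasi-minimizers subconverge to minimizers, with local Hausdorff convergence of the boundaries. So there is $\tau_0(n)\in(0,1)$ such that, for $\omega\le\omega(\bar\eta)$, the $\bar\eta$-flatness of a ball $B_\rho(x)$ implies that of $B_{\tau_0\rho}(x)$. Iterate this with $\bar\eta=\min\{\eta_0,\tau_0\eta\}$.
\end{proof}

Finally, let $\mathbf\Phi_A(E;U)=\int_{U\cap\partial^*E}\langle A\nu_E,\nu_E\rangle^{1/2}d\Hn$. We use the following theorem of D.~Simmons \cite{Simm}.

\begin{Thm}\label{simm}
Let $E$ have locally finite perimeter in an open set $U$, with $\partial E$ equal to the support of its perimeter measure. Suppose that
\[
\mathbf\Phi_A(E;B_r(x))\le\mathbf\Phi_A(F;B_r(x))+Cr^{n-1+\mu}
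\]
whenever $E\triangle F\Subset B_r(x)\Subset U$ and $r$ is small. Then $U\cap\partial^*E$ is a $C^{1,\mu/4}$-hypersurface, relatively open in $\partial E$. The set $U\cap\partial E\setminus\partial^*E$ is empty if $n\le7$ and has dimension at most $n-8$ otherwise.
\end{Thm}

\section{Change of variables and elimination of intermediate values}\label{s3}

From now on $u$ is a $\kappa$-minimizer. As in \cite{ELP,Simm}, we freeze the coefficients at $x_0\in\Omega$ by means of $T_{x_0}(x)=A(x_0)^{-1/2}(x-x_0)$.

\begin{Prop}[Invariance under $T_{x_0}$]
The function $u\circ T_{x_0}^{-1}$ is a $\kappa$-minimizer in $T_{x_0}(\Omega)$ for the matrix field $A(x_0)^{-1/2}(A\circ T_{x_0}^{-1})A(x_0)^{-1/2}$, which equals $I$ at the origin.
\end{Prop}
\begin{proof}
By the area formula, the change of variables multiplies both terms of \eqref{defF} and the integral of $|u-v|$ by the same factor $\det A(x_0)^{-1/2}$.
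\end{proof}

The conclusions of Theorem \ref{main} are invariant under affine maps. In studying a point $x_0\in J_u\cup(\Omega\setminus S_u)$ we may therefore assume that $x_0=0$ and $A(0)=I$. After adding a constant to $u$, the set $\mathcal C$ of its approximate limits at the origin is $\{0\}$ (the \emph{continuity case}) or $\{0,a\}$ with $a>0$ (the \emph{jump case}).

\begin{Prop}[Elimination]\label{elim}
Let $z=\operatorname{dist}(u,\mathcal C)$. Then $\sup_{B_r}z\to0$ as $r\to0$.
\end{Prop}
\begin{proof}
Let $N>\|u\|_\infty$, let $\e>0$ be small and let $k\in[\e,2\e]$. Set
\[
X(\rho)=|\{z>k\}\cap B_\rho|+\Hn(\{z>k\}\cap\partial B_\rho).
\]
If $v\in SBV(\Omega)$, $|v|\le N$ and $v=u$ on $\{z\le k\}$, comparison with $v\one_{B_\rho}+u\one_{\Omega\setminus B_\rho}$ gives
\begin{equation}\label{wall}
\F(u;B_\rho)\le\F(v;B_\rho)+CX(\rho)\qquad\text{for a.e.\ small }\rho.
\end{equation}
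We shall prove that, with $C$ independent of $k$,
\begin{equation}\label{goal}
|D(z-k)_+|(B_\rho)\le CX(\rho)\qquad\text{for a.e.\ small }\rho.
\end{equation}
Averaging in $\rho$ then gives the hypothesis of Lemma \ref{DG} with $M=1$ and $\sigma=\e$. Since $|\{z>\e\}\cap B_r|=o(r^n)$, we obtain $z\le2\e$ near the origin, as required.

Choose $\ell_0\in(0,N)$ with $g(2\ell_0)<g(2N)$. In the jump case we also require $\ell_0<a/4$ and $g(2\ell_0)<g(a/2)$. Assume $8\e\le\ell_0$. By concavity,
\begin{equation}\label{sec}
g(t)-g(t')\ge c(t-t')\qquad\text{if }0\le t'\le t\le2N\text{ and }t'\le2\ell_0.
\end{equation}

In the continuity case, let $v$ be the truncation of $u$ at $\pm k$. Then $[v]\le2k$ and $[(z-k)_+]\le[u]-[v]$. Moreover $\nabla v=0$ on $\{z>k\}$, and $|\nabla u|\le|\nabla u|^2+1$. Hence \eqref{goal} follows from \eqref{wall} and \eqref{sec}.

In the jump case we write $(z-k)_+=f_1+f_2+b$, where
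\[
f_1=(u-a-k)_+,\qquad f_2=(-k-u)_+,\qquad b=(\min\{u-k,\,a-k-u\})_+ .
\]

\textbf{Step 1.} \emph{Rounding.} Let $L=a-2k$ and let $\bar u$ be the truncation of $u$ to $[-k,a+k]$. For $t\in(k,a-k)$ define $v_t=k$ on $\{k<u\le t\}$, $v_t=a-k$ on $\{t<u<a-k\}$, and $v_t=\bar u$ elsewhere. For a.e.\ $t$ we have $v_t\in SBV(\Omega)$, and $\nabla v_t=0$ on $\{z>k\}$. We apply \eqref{wall} to $v_t$ and average over $t$.

The new jumps lie on $\partial^*\{u>t\}\setminus J_u$ and have size $L$. By the coarea formula their mean cost is at most $C\int_{\{z>k\}\cap B_\rho}|\nabla u|$.

At a point of $J_u$, let $\ell$ be the length of $(u^-,u^+)\cap(k,a-k)$, and let $q=[\bar u]-\ell\in[0,4k]$. Then $[v_t]=q+L$ for a fraction $\ell/L$ of the thresholds, and $[v_t]=q$ for the others. The mean decrease of $g$ is therefore $g([u])-g([\bar u])+H(\ell)$, where
\[
H(\ell)=g(q+\ell)-\Big(1-\frac\ell L\Big)g(q)-\frac\ell Lg(q+L).
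\]
The function $H$ is concave and vanishes at $0$ and $L$. As $\e\to0$, $H(L/2)$ tends to $g(a/2)-g(a)/2$, which is positive because $g$ is concave and not linear on $[0,a]$. So $H(\ell)\ge c\min\{\ell,L-\ell\}$ for small $\e$. Absorbing the cost of the new jumps by Young's inequality, we get
\begin{equation}\label{round}
\int_{\{z>k\}\cap B_\rho}|\nabla u|+\int_{J_u\cap B_\rho}\big(g([u])-g([\bar u])+\min\{\ell,L-\ell\}\big)\,d\Hn\le CX(\rho).
\end{equation}

Since $[b]\le\min\{\ell,L-\ell\}$, this bounds $|Db|(B_\rho)$. Next, $[f_1]+[f_2]=[u]-[\bar u]\le2N$. If $\ell\le\ell_0$, then $[\bar u]\le2\ell_0$ and \eqref{sec} applies. If $\ell_0\le\ell\le L-\ell_0$, then $\min\{\ell,L-\ell\}\ge\ell_0$. With $J^*=\{x\in J_u:\ell>L-\ell_0\}$, it follows from \eqref{round} that
\begin{equation}\label{offJ}
|Db|(B_\rho)+|Df_1|(B_\rho\setminus J^*)+|Df_2|(B_\rho\setminus J^*)\le CX(\rho).
\end{equation}

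\textbf{Step 2.} \emph{Jumps across the whole gap.} For $h\in(0,N)$ let $W_h=\{f_1>h\}$. Let $v=0$ on $W_h$ and $v=\max\{u,-k\}$ elsewhere. Outside $\partial^*W_h$, neither the gradient nor the opening increases. On $J^*$ we have $[u]\ge a/2$ and $u^-\le k+\ell_0$. Hence $[v]\le2\ell_0$ on $J^*\cap\partial^*W_h$, and there $g$ decreases by at least $g(a/2)-g(2\ell_0)>0$. By \eqref{wall},
\[
\Hn(\partial^*W_h\cap B_\rho\cap J^*)\le C\Hn(\partial^*W_h\cap B_\rho\setminus J^*)+CX(\rho).
\]
Integrating in $h$ and using \eqref{offJ}, we find $|Df_1|(B_\rho\cap J^*)\le CX(\rho)$. The same argument for $a-u$ bounds $|Df_2|(B_\rho\cap J^*)$. This proves \eqref{goal}.
\end{proof}

\section{The free interface at a jump point}\label{s4}

In the jump case we set $E=\{u>a/2\}$. By Proposition \ref{elim},
\[
\e(r):=\sup_{B_r}|u-a\one_E|\to0\qquad\text{as }r\to0.
\]
For small $r$, the function $\one_E$ is a Lipschitz function of $u$ in $B_r$, so $E$ has finite perimeter there.

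We say that a statement about balls $B_r(x)$ holds \emph{near the origin} if it holds whenever $|x|+r$ is small enough. The threshold may depend on all parameters chosen before.

\begin{Prop}\label{interface}
In the jump case the following statements hold.
\begin{itemize}
\item[(i)] $E$ is an $\omega(r)$-quasi-minimizer in $B_r$, with $\omega(r)\to0$ as $r\to0$.
\item[(ii)] For every $\eta>0$, the balls near the origin that are centred on $\partial E$ are $\eta$-flat.
\item[(iii)] There are $r_0,C_1>0$ such that, if $G=E^+\cap B_{r_0}$ or $G=E^-\cap B_{r_0}$, then
\begin{align}
|D\phi|(\R^n)&\le3|D\phi|(G),\label{trace}\\
\F(u;G)&\le\F(u+\phi;G)+C_1|D\phi|(G)\label{OM}
\end{align}
for every bounded $\phi\in SBV(\R^n)$ that has compact support in $B_{r_0}$ and vanishes outside $G$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $E\triangle F\Subset B\subset B_r$, where $B$ is a ball, and put $v=u+a(\one_F-\one_E)$ and $\e=\e(r)$. Then $\nabla v=\nabla u$, and $[v]=[u]$ outside $\partial^*E\cup\partial^*F$. In $B_r$ we have
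\[
[u]\ge a-2\e\ \text{ on }\partial^*E,\qquad[v]\le a+2\e\ \text{ on }\partial^*F,\qquad[v]\le2\e\ \text{ outside }\partial^*F.
\]
Moreover $\kappa\int|u-v|\le\kappa ar\,P(E\triangle F)$, and $A\to I$ at the origin. Minimality gives $(g(a)-o(1))P(E;B)\le(g(a)+o(1))P(F;B)$ as $r\to0$, which is (i).

The sets $E/r$ converge in $L^1_{\rm loc}$ to a half-space. By the density estimates their boundaries converge locally in the Hausdorff sense. So for small $r$ all balls $B_r(x)$ with $x\in\partial E\cap B_r$ are $\eta'$-flat, and (ii) follows from Lemma \ref{flat}.

For (iii), let $W\subset G$ have finite perimeter, with $W\Subset B_{r_0}$, and take $F=E\triangle W$. Now the opening changes only on $\partial^*W$. On $\partial^*W\cap\partial E$ it drops from at least $a-2\e$ to at most $2\e$. For small $r_0$, the same comparison gives
\[
\Hn(\partial^*W\cap\partial E)\le2\Hn(\partial^*W\cap G).
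\]
Applying this to the level sets of $\phi_+$ and $\phi_-$, we obtain \eqref{trace} from the coarea formula.

Finally, on $\partial E$ we have $[u]\ge a/2$, so $g([u+\phi])\le g([u])+g'(a/2)[\phi]$. Also $\int|\phi|\le r_0|D\phi|(\R^n)$. Thus \eqref{OM} follows from minimality and \eqref{trace}.
\end{proof}

In the continuity case we take $G=B_{r_0}$, and \eqref{trace} and \eqref{OM} are immediate. In both cases we call $B_r(x)$ \emph{admissible} if $B_r(x)\subset G$ or, in the jump case, if $x\in\partial E$. We set
\[
M(x,r)=\operatorname*{osc}_{G\cap B_r(x)}u .
\]
By Proposition \ref{elim}, $M(x,r)\to0$ as $|x|+r\to0$.

\section{Oscillation estimates}\label{s5}

A variation of size $M$ across a distance $r$ can be realized elastically or by a crack. The corresponding stresses are $M/r$ and $g(M)/M$, and we put
\[
s(M,r)=\min\{M/r,\ g(M)/M\}.
\]

\begin{Lem}[Caccioppoli inequality]\label{cacc}
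There is $s_0\ge1$ such that the following holds near the origin. Let $M(x,r)\le M\le t_0$ and $s=s(M,r)\ge s_0$. Then
\begin{equation}\label{cac}
\int_{G\cap B_{r/2}(x)}|\nabla u|^2\,dy+\frac{g(M)}M\int_{J_u\cap G\cap B_{r/2}(x)}[u]\,d\Hn\le CsMr^{n-1}.
\end{equation}
Moreover, for every $\sigma\in(0,1)$ there is $\delta(\sigma)>0$ such that, for every $\bar c\in\R$,
\begin{equation}\label{osc}
|\{|u-\bar c|>\sigma M\}\cap G\cap B_r(x)|\le\delta(\sigma)r^n\quad\Longrightarrow\quad M(x,r/2)\le4\sigma M.
\end{equation}
\end{Lem}
\begin{proof}
All balls are centred at $x$. Let $k\ge\inf_{G\cap B_r}u$ and $f=(u-k)_+\one_G$, so that $0\le f\le M$ in $B_r$. For $r/2\le\rho<R\le r$ set
\[
V=|\{f>0\}\cap B_R|,\qquad Q=\frac{Mr}{(R-\rho)^2}V .
\]
We claim that there is a Lipschitz function $\zeta$, with $\one_{B_\rho}\le\zeta\le\one_{B_R}$ and $|\nabla\zeta|\le C/(R-\rho)$, such that
\begin{equation}\label{Y}
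Y:=\int\zeta|\nabla f|^2\,dy+\frac{g(M)}M\int_{J_f\cap G}\zeta[f]\,d\Hn\le CsQ+C\int_G\zeta\,d|Df|.
\end{equation}

Suppose first that $s=M/r$. Take $\zeta=\chi^2$, with $\chi$ a standard cut-off function, and $\phi=-\zeta f$. On $\{f>0\}$, convexity gives
\begin{equation}\label{convex}
\langle A\nabla(u+\phi),\nabla(u+\phi)\rangle\le(1-\zeta)\langle A\nabla u,\nabla u\rangle+4f^2\langle A\nabla\chi,\nabla\chi\rangle .
\end{equation}
In $G$ we have $[u+\phi]=[u]-\zeta[f]$. Furthermore $|D\phi|(G)\le\int_G\zeta\,d|Df|+CQ$. So \eqref{Y} follows from \eqref{OM} and \eqref{g2}.

Suppose instead that $s=g(M)/M$. Take $\phi=-f\one_{B_{\rho'}}$. For a.e.\ $\rho'$, the new jump on $\partial B_{\rho'}$ contributes at most $CsM\,\Hn(\{f>0\}\cap\partial B_{\rho'})$ to the right-hand side of \eqref{OM}. Using \eqref{g2} and averaging over $\rho'\in(\rho,R)$, we obtain \eqref{Y} with a radial, piecewise linear $\zeta$.

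Since $s|\nabla f|\le|\nabla f|^2+s^2$, $s\le g(M)/M$ and $sV\le Q$, we have
\[
s\int_G\zeta\,d|Df|\le Y+sQ .
\]
If $s_0$ is large, the last term of \eqref{Y} can be absorbed. Thus $Y\le CsQ$ and $\int_G\zeta\,d|Df|\le CQ$. The choice $k=\inf_{G\cap B_r}u$, $\rho=r/2$, $R=r$ gives \eqref{cac}.

By \eqref{trace}, we also have $|Df|(B_\rho)\le3|D(\zeta f)|(G)\le CQ$. The same holds with $-u$ in place of $u$. To prove \eqref{osc}, we may assume that $\bar c$ lies between the infimum and the supremum of $u$ on $G\cap B_r$. Then Lemma \ref{DG} applies to $z=(u-\bar c)_\pm\one_G$.
\end{proof}

\begin{Prop}[Decay of subcritical oscillations]\label{decay}
There are $\tau_1,\e_1\in(0,1)$ with the following property. If $B_r(x)$ is admissible, $|x|+r\le\e_1$, and $M\ge M(x,r)$ satisfies
\begin{equation}\label{sub}
r\le\e_1M,\qquad M^2\le\e_1rg(M),
\end{equation}
then $M(x,\tau_1r)\le\tau_1^\gamma M$. Consequently $M(x,\rho)\le C(\rho/r)^\gamma M$ for all $\rho\le r$.
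\end{Prop}
\begin{proof}
We choose $\tau_1<1/8$ below, depending only on $n$ and $\gamma$. Suppose that the first assertion fails for $x_h,r_h,M_h$, with $\e_1=\e_h\to0$. Then $M_h\to0$ and $s_h:=s(M_h,r_h)=M_h/r_h\to\infty$. Let $G_h=(G-x_h)/r_h$ and
\[
v_h(y)=\frac{u(x_h+r_hy)-c_h}{M_h},
\]
with $c_h$ chosen so that $0\le v_h\le1$ on $G_h\cap B_1$. By \eqref{cac} and \eqref{sub},
\[
\int_{G_h\cap B_{1/2}}|\nabla v_h|^2\,dy\le C,\qquad\int_{J_{v_h}\cap G_h\cap B_{1/2}}[v_h]\,d\Hn\le C\e_h .
\]
By Proposition \ref{interface}(ii), along a subsequence $G_h\cap B_1$ converges to $H\cap B_1$, where $H$ is $\R^n$ or an open half-space with $0\in\partial H$. Each compact subset of $H\cap B_1$ eventually lies in $G_h$. Hence, for some $v\in H^1(H\cap B_{1/2})$, we may assume that $v_h\one_{G_h}\to v\one_H$ in $L^1(B_{1/2})$ and $\nabla v_h\one_{G_h}\rightharpoonup\nabla v\,\one_H$ in $L^2(B_{1/2})$.

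If $\varphi$ is smooth, adding $t\varphi\one_G$ to $u$ does not change the jumps inside $G$. Letting $t\to0$ in \eqref{OM} and rescaling, we get
\[
\Big|\int_{G_h}\langle A(x_h+r_hy)\nabla v_h,\nabla\varphi\rangle\,dy\Big|\le\frac{C_1}{2s_h}\int|\nabla\varphi|\,dy\qquad\text{for }\varphi\in C_c^\infty(B_{1/2}).
\]
So $v$, or its even reflection, is harmonic in $B_{1/2}$ with values in $[0,1]$. Thus $|v(y)-v(0)|\le C_n|y|$ in $B_{1/4}$.

With $\sigma=3C_n\tau_1$, the measure of $\{|v_h-v(0)|>\sigma\}\cap G_h\cap B_{2\tau_1}$ tends to zero. We apply \eqref{osc} in $B_{2\tau_1r_h}(x_h)$ and obtain $M(x_h,\tau_1r_h)\le12C_n\tau_1M_h$ for large $h$. This is a contradiction if $12C_n\tau_1\le\tau_1^\gamma$.

By \eqref{g1} and \eqref{gamma}, the conditions \eqref{sub} pass from $(M,r)$ to $(\tau_1^\gamma M,\tau_1r)$. The last assertion follows by iteration.
\end{proof}

The function $t^2/g(t)$ increases continuously from $0$ to $\infty$. We define the \emph{critical amplitude} $m(r)$ by
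\[
m(r)^2=\tfrac12\e_1\,r\,g(m(r)).
\]
Since $g(t)\ge ct^\vartheta$ near zero, for small $r$ we have
\begin{equation}\label{crit}
m(r)\ge cr^{1/(2-\vartheta)},\qquad g(m(r))\ge cr^{d}.
\end{equation}

\begin{Cor}\label{good}
Let $B_r(x)$ be an admissible ball near the origin with $M(x,r)\le m(r)$. Then $x$ has a neighbourhood $U$ such that $J_u\cap G\cap U=\emptyset$. If $x\in\partial E$, then also $M(y,\rho)\le C_U\rho^\gamma$ for $y\in\partial E\cap U$ and $\rho\le r/2$.
\end{Cor}
\begin{proof}
For small $r$, the pair $(m(r),r/2)$ satisfies \eqref{sub}. So Proposition \ref{decay} applies to every admissible ball $B_{r/2}(y)$ with $y\in B_{r/2}(x)$. If $B_r(x)\subset G$, this excludes jump points from $B_{r/2}(x)$. If $x\in\partial E$, it gives the bound on $M(y,\rho)$.

In the latter case, let $w\in G$ be close to $x$ and let $\rho=\operatorname{dist}(w,\partial E)$. Then $M(w,\rho)\le C_U(2\rho)^\gamma$. By \eqref{gamma}, the pair $(C_U(2\rho)^\gamma,\rho)$ satisfies \eqref{sub} once $\rho$ is small. Proposition \ref{decay} in $B_\rho(w)\subset G$ shows that $w\notin J_u$.
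\end{proof}

Above the critical amplitude, the oscillation is controlled by the energy.

\begin{Lem}\label{super}
If $B_r(x)$ is an admissible ball near the origin and $M(x,r)>m(r)$, then
\begin{equation}\label{rec}
g(M(x,r/2))\le\tfrac14g(M(x,r))+C_2r^{1-n}\F(u;G\cap B_r(x)).
\end{equation}
\end{Lem}
\begin{proof}
Write $M=M(x,r)$. Near the origin $M\le t_0$ and $s(M,r)\ge s_0$. Choose $\sigma$ with $(4\sigma)^{\theta_0}=1/4$, and let $\delta'>0$ be small. We may assume that $\F(u;G\cap B_r(x))\le\delta'g(M)r^{n-1}$, since otherwise \eqref{rec} holds with $C_2=1/\delta'$.

We have $rg(M)\le2M^2/\e_1$, and $[u]\le g([u])M/g(M)$ in $G\cap B_r(x)$. By H\"older's inequality,
\[
|Du|(G\cap B_r(x))\le C\sqrt{\delta'}\,Mr^{n-1}.
\]
If the ball is $\eta$-flat or lies in $G$, then $G\cap B_r(x)$ contains a spherical cap or a ball whose complement in $G\cap B_r(x)$ has measure at most $C\eta r^n$. The Poincar\'e inequality on this convex set gives a constant $\bar c$ with
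\[
|\{|u-\bar c|>\sigma M\}\cap G\cap B_r(x)|\le C(\eta+\sigma^{-1}\sqrt{\delta'})r^n .
\]
For small $\eta$ and $\delta'$, \eqref{osc} yields $M(x,r/2)\le4\sigma M$. We conclude by \eqref{g1}.
\end{proof}

Fix $r_1>0$ so small that \eqref{crit}, Corollary \ref{good} and Lemma \ref{super} apply whenever $|x|,r\le r_1$. We define
\[
\Sigma_G=\{x\in B_{r_1}:\ M(x,r)>m(r)\text{ for all }r\le r_1\},
\]
where in the jump case we include only points $x\in\partial E$.

\section{Energy estimate in a boundary layer}\label{s6}

This section concerns the jump case. For $x\in\partial E$ we put
\[
\Theta(x,r)=r^{n-1}g(M(x,r)).
\]
Given an $\eta$-flat ball $B_r(x)$, we use coordinates centred at $x$ in which $e_n$ is the direction of flatness and points into $G$. For $t\le r/2$ we set
\[
Z_t=G\cap\big(\mathbf D_{r/2}\times(-t,t)\big).
\]

\begin{Lem}[Layer estimate]\label{layer}
For every $\beta\in(0,1)$ there is $C_3=C_3(n,\beta)$ such that, for every $\tau\in(0,1/2)$, the following holds near the origin. If $x\in\partial E$ and $M(x,r)>m(r)$, then
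\[
\F(u;Z_t)\le C_3(t/r)^\beta\,\Theta(x,r)\qquad\text{for }\tau r\le t\le r/2 .
\]
\end{Lem}
\begin{proof}
Write $M=M(x,r)$ and $\mathcal E(t)=\F_0(u;Z_t)$. Choose $\omega\in(0,1/4)$ with $1-2\omega\ge\beta(1+2\omega)(1+\omega)$. By Proposition \ref{interface}(ii) and \eqref{crit}, near the origin the ball is $\eta$-flat with $\eta=\omega\tau$, and
\[
(1-\omega)\F_0\le\F\le(1+\omega)\F_0,\qquad C_1M\le\omega g(M),\qquad C_1^2r\le\omega g(M).
\]
If the jumps of a function $w$ in a set $Z$ are at most $M$, it follows that
\begin{equation}\label{tv}
C_1|Dw|(Z)\le\omega\F_0(w;Z)+r^{-1}g(M)|Z| .
\end{equation}

First replace $u$ in $G\cap B_{3r/4}(x)$ by a constant between its infimum and its supremum there. The new jump inside $G$ lies on the sphere and has size at most $M$. By \eqref{OM} and \eqref{tv},
\begin{equation}\label{top}
\mathcal E(r/2)\le C(n)\Theta(x,r).
\end{equation}

Now let $\tau r<t<r/2$. The top face $\mathbf D_{r/2}\times\{t\}$ lies in $G$, and the bottom face does not meet $\overline G$. Define
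\[
v(y)=u(y',t)\ \text{ in }Z_t,\qquad v=u\ \text{ elsewhere}.
\]
For a.e.\ $t$ this is an $SBV$ function with no jump on the top face. On the lateral face its jump inside $G$ is at most $M$, over an area at most $C(n)r^{n-2}t$. Since $Z_t\subset\{y_n\ge-\eta r\}$, \eqref{slice} gives
\[
\F_0(v;Z_t)\le(t+\eta r)e(t)\le(1+\omega)\,t\,\mathcal E'(t)\qquad\text{for a.e.\ }t.
\]
We apply \eqref{OM} with $\phi=v-u$ and use \eqref{tv} for both $u$ and $v$. As $|Z_t|\le C(n)r^{n-1}t$, we obtain
\[
(1-2\omega)\mathcal E(t)\le(1+2\omega)(1+\omega)\,t\,\mathcal E'(t)+C(n)g(M)r^{n-2}t .
\]
Hence $(t^{-\beta}\mathcal E)'\ge-C(n)g(M)r^{n-2}t^{-\beta}$ almost everywhere. Since $\mathcal E$ is nondecreasing, we may integrate this inequality from $t$ to $r/2$. The result follows from \eqref{top}.
\end{proof}

\begin{Prop}\label{dim}
In the jump case, for every $\beta\in(0,1)$ there is $r_2>0$ such that
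\[
\dimH(\Sigma_G\cap B_{r_2})\le n-2+d+2(1-\beta).
\]
\end{Prop}
\begin{proof}
Let $\tau=2^{-J}$, with $J\ge3$ to be chosen. Let $B_r(x)$ be a ball near the origin with $x\in\Sigma_G$. Choose a maximal $\tau r/4$-separated family $\{x_i\}$ in $\Sigma_G\cap B_{r/4}(x)$, so that the balls $B_{\tau r/4}(x_i)$ cover this set. We claim that
\begin{equation}\label{children}
\sum_i\Theta(x_i,\tau r)\le C_4\tau^\beta\,\Theta(x,r),
\end{equation}
with $C_4$ independent of $\tau$.

Put $\rho_j=2^j\tau r$. Iterating \eqref{rec} from $\rho_{J-2}=r/4$ down to $\rho_0$ gives
\[
g(M(x_i,\tau r))\le C\tau^2g(M(x,r))+C\sum_{j=1}^{J-2}4^{-j}\rho_j^{1-n}\F(u;G\cap B_{\rho_j}(x_i)).
\]
By flatness, the points $x_i$ lie in the slab $\{|y_n|\le\tau r\}$. So there are at most $C(n)\tau^{1-n}$ of them. For the same reason, for fixed $j$ the sets $G\cap B_{\rho_j}(x_i)$ lie in $Z_{2\rho_j}$ and overlap at most $C(n)2^{j(n-1)}$ times. We multiply by $(\tau r)^{n-1}$, sum over $i$ and use Lemma \ref{layer}:
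\[
\sum_i\Theta(x_i,\tau r)\le C\tau^2\Theta(x,r)+C\sum_{j=1}^{J-2}4^{-j}(2^j\tau)^\beta\,\Theta(x,r).
\]
This proves \eqref{children}.

Now fix $\tau$ so that $C_4\tau^\beta\le\tau^{2\beta-1}$. Then choose $r_2$ so small that \eqref{children} holds whenever $|x|+r\le20r_2$. If $\Sigma_G\cap B_{r_2}$ contains a point $x$, it is contained in $B_{r/4}(x)$ with $r=8r_2$. Apply \eqref{children} to $B_r(x)$, then to each $B_{\tau r}(x_i)$, and so on. After $j$ steps, $\Sigma_G\cap B_{r_2}$ is covered by $N_j$ balls of radius $\tau^jr/4$ centred on $\Sigma_G$. By \eqref{crit},
\[
cN_j(\tau^jr)^{n-1+d}\le\tau^{j(2\beta-1)}\Theta(x,r).
\]
So the dimension is at most $n-1+d-(2\beta-1)$.
\end{proof}

\section{Proof of the main theorem}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} \emph{Proof of c).} In $\Omega\setminus K$ the function $u$ belongs to $H^1_{\rm loc}$ and satisfies $|\operatorname{div}(A\nabla u)|\le\kappa/2$. So it is of class $C^{1,\mu}_{\rm loc}$ there.

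Let $x_0\in\Omega\setminus S_u$, normalized as in Section \ref{s3}. By Corollary \ref{good}, $K\cap B_{r_1}\subset\Sigma_G$. Let $x\in\Sigma_G$ and suppose that $\F(u;B_r(x))=o(r^{n-1+d})$. Since $1/4<2^{-d}$, iterating \eqref{rec} gives $g(M(x,2^{-j}r_1))=o(2^{-jd})$. This contradicts \eqref{crit}.

So the finite measure $\F(u;\cdot)$ has positive upper $(n-1+d)$-dimensional density at every point of $\Sigma_G$, and $\dimH\Sigma_G\le n-1+d$. Countably many such neighbourhoods cover $\Omega\setminus S_u$, and $\dimH S_u\le n-1$. Letting $\vartheta\downarrow\theta$ proves c).

\textbf{Step 2.} \emph{Regularity at subcritical points.} Let $\Gamma$ be the set of points of $K$ near which $K$ is a $C^{1,\mu/4}$-hypersurface and $u$ extends continuously to $K$ from each side, with distinct limits. Then $\Gamma$ is relatively open in $K$ and $\Gamma\subset J_u$.

Let $x_0\in J_u$ be normalized as before. Let $\Sigma$ be the union of the two sets $\Sigma_G$ given by the two sides $G=E^\pm\cap B_{r_0}$, and let $x\in\partial E\cap B_{r_1}\setminus\Sigma$. By Corollary \ref{good}, $x$ has a neighbourhood $U$ in which $u$ has no jumps in $E^+\cup E^-$. Thus $K\cap U=\partial E\cap U$. Moreover, on small balls of radius $\rho$ centred on $\partial E\cap U$, the oscillation of $u$ on each side is at most $C_U\rho^\gamma$. In the rest of this step, constants may depend on $U$.

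We check the hypothesis of Theorem \ref{simm} near $x$. Let $E\triangle F\Subset B_r(y)$. We may assume that $B_r(y)$ meets $\partial E$. Then there are constants $c^\pm$, with $c^+-c^-\ge a/2$, such that $\bar u=c^+\one_{E^+}+c^-\one_{E^-}$ satisfies $|u-\bar u|\le Cr^\gamma$ in $B_{2r}(y)$. Let $\chi$ be a cut-off function between $B_r(y)$ and $B_{2r}(y)$, and set
\[
v=u+\chi^2(\bar u-u)+(c^+-c^-)(\one_F-\one_E).
\]
As in \eqref{convex}, the bulk energy increases by at most $Cr^{n-2+2\gamma}$. In $B_r(y)$ we have $v=c^-+(c^+-c^-)\one_F$. The opening of $u$ on $\partial E\cap B_{2r}(y)$, and that of $v$ on the part of this set outside $B_r(y)$, differ from $c^+-c^-$ by at most $Cr^\gamma$. Since $g$ is Lipschitz away from zero and $P(E;B_{2r}(y))\le Cr^{n-1}$, minimality yields
\[
g(c^+-c^-)\big(\mathbf\Phi_A(E;B_r(y))-\mathbf\Phi_A(F;B_r(y))\big)\le C\big(r^{n-2+2\gamma}+r^{n-1+\gamma}+r^n\big).
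\]
By \eqref{gamma}, the right-hand side is at most $Cr^{n-1+\mu}$. Theorem \ref{simm} shows that the points of $\partial E$ near $x$ belong to $\Gamma$, apart from a set that is empty or has dimension at most $n-8$.

Combining this with Proposition \ref{dim}, for every $\beta\in(0,1)$ we find $r_2>0$ such that
\begin{equation}\label{local}
\dimH\big((\partial E\setminus\Gamma)\cap B_{r_2}\big)\le n-2+d+2(1-\beta).
\end{equation}

\textbf{Step 3.} \emph{Proof of a) and b).} For $j\ge1$ let $J^j=\{x\in J_u:[u](x)\ge1/j\}$, and let $x_0\in J^j$. By Proposition \ref{elim}, the jumps of $u$ inside $E^+\cup E^-$ are smaller than $1/j$ near $x_0$. Hence $J^j\subset\partial E$ in a neighbourhood of $x_0$, and \eqref{local} bounds the dimension of $J^j\setminus\Gamma$ there. Countably many such neighbourhoods cover $J^j$, and $J_u=\bigcup_jJ^j$. Therefore
\[
\dimH(J_u\setminus\Gamma)\le n-2+d+2(1-\beta).
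\]
The set $\Gamma$ does not depend on $\beta$ or $\vartheta$, so b) follows as $\beta\uparrow1$ and $\vartheta\downarrow\theta$.

Finally, $\partial E$ has positive $\Hn$-measure in every neighbourhood of the jump point $x_0$. For $\beta$ close to $1$, \eqref{local} then gives $x_0\in\overline\Gamma$. So $\Gamma$ is dense in $K$, which completes the proof of a).
\end{proof}

\section{An application to a problem with a fidelity term}\label{s8}

Given $f\in L^\infty(\Omega)$, consider the cohesive counterpart of the Mumford--Shah problem:
\begin{equation}\label{P}
\min\Big\{\F(v;\Omega)+\int_\Omega|v-f|^2\,dx:\ v\in SBV(\Omega)\cap L^\infty(\Omega)\Big\}.\tag{$P$}
\end{equation}

\begin{Thm}
Problem \eqref{P} has a solution. Every solution $u$ satisfies the conclusions of Theorem \ref{main}, and
\[
\F(u;\Omega)=\int_{\Omega\setminus K}\langle A\nabla u,\nabla u\rangle\,dx+\int_\Gamma g([u])\langle A\nu_\Gamma,\nu_\Gamma\rangle^{1/2}\,d\Hn .
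\]
\end{Thm}
\begin{proof}
Let $N=\|f\|_\infty$. Truncation at $\pm N$ does not increase $\F$, and it strictly decreases the fidelity term unless $|v|\le N$ already. So we may restrict to $|v|\le N$. Existence follows from Ambrosio's compactness and semicontinuity theorems \cite[Theorems 4.7 and 4.8]{AFP}. Semicontinuity for continuous $A$ reduces to the case $A=I$ by freezing the coefficients on small disjoint balls.

Let $u$ be a solution, $v$ a competitor and $\bar v$ its truncation. Then
\[
\F(u;\Omega)\le\F(\bar v;\Omega)+4N\int_\Omega|u-\bar v|\,dx\le\F(v;\Omega)+4N\int_\Omega|u-v|\,dx .
\]
Thus $u$ is a $4N$-minimizer and Theorem \ref{main} applies. The formula for the energy holds because $|K|=0$ and $\Hn(J_u\setminus\Gamma)=0$.
\end{proof}

\end{document}
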